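\documentclass[12pt]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage[bookmarks=false]{hyperref}

\def\O{{\mathcal{O}}}
\def\ol{\overline}
\def\F{{\mathcal{F}}}
\def\K{{\mathbb{K}}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\mult}{mult}
\DeclareMathOperator{\rank}{rank}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{notation}[thm]{Notation}
\theoremstyle{remark}
\newtheorem{eg}[thm]{Example}
\newtheorem{cl}[thm]{Claim}
\numberwithin{equation}{section}

\title[The Albanese morphism in Kodaira dimension zero]{Surjectivity of the Albanese morphism in Kodaira dimension zero and positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\tolerance = 9999

\begin{abstract}
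By a theorem of Kawamata, a complex projective manifold of Kodaira dimension zero maps onto its Albanese variety.
We prove this in every positive characteristic for smooth projective varieties of numerical Kodaira dimension at most two, in the sense that $h^0(mK_X+H)=O(m^2)$ for ample $H$.
No condition is imposed on the dimension, on the fibers, or on the action of Frobenius, and no minimal model is needed.
The result covers all threefolds of Kodaira dimension zero.
We also prove Iitaka's conjecture over curves of genus at least two when the generic fiber has numerical Kodaira dimension at most one.
The main point is to pass from pseudo-effectivity to effectivity without the abundance conjecture.
\end{abstract}

\maketitle

\section{Introduction}\label{section:intro}
A starting point of the classification of irregular varieties is Kawamata's theorem:
in characteristic zero, if $X$ is smooth and projective with $\kappa(X)=0$, then its Albanese morphism is surjective with connected fibers~\cite{Kaw81}.
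In positive characteristic, even the surjectivity is an open problem, and the known results fall into two groups.
The first group assumes that Frobenius acts non-nilpotently.
Hacon, Patakfalvi and Zhang proved surjectivity when the Frobenius stable Kodaira dimension is zero~\cite{HPZ19} (see also~\cite{Bau24}), and Ejiri treated $F$-split varieties~\cite{Eji17}.
The second group assumes that $-K_X$ is nef, which for $\kappa(X)=0$ means that $K_X$ is torsion.
Ejiri settled this case when the geometric generic fiber is $F$-pure~\cite{Eji17}.
Ejiri and Patakfalvi proved surjectivity with no assumption on the fibers~\cite{EP23}, and Fan and Zhang then determined the structure of the morphism~\cite{FZ26}.

Here we prove surjectivity for a class of varieties defined by neither type of condition.
Let us say that a Cartier divisor $D$ on a projective variety has \textit{growth at most $d$} if $h^0(mD+H)=O(m^d)$ for every ample divisor $H$.
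This is one of the standard ways to bound the numerical Kodaira dimension.
For nef $D$ it is equivalent to $D^{d+1}\equiv0$.

\begin{thm}\label{thm:alb}
Let $X$ be a smooth projective variety over an algebraically closed field of characteristic $p>0$.
Assume that $\kappa(X)=0$ and that $K_X$ has growth at most two.
Then the Albanese morphism of $X$ is surjective.
In particular, $b_1(X)\le2\dim X$, with equality if and only if $X$ is birational to an abelian variety.
\end{thm}

The abundance conjecture predicts that $K_X$ has growth at most zero whenever $\kappa(X)=0$.
In positive characteristic this is unknown beyond dimension three, even for minimal varieties of numerical dimension one (for threefolds, see~\cite{BWX26,OAI26}).
Our proof does not establish abundance but bypasses it.

Theorem~\ref{thm:alb} rests on the following case of Iitaka's conjecture, which is false in general in positive characteristic~\cite{CEKZ21}.
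The geometric generic fiber is allowed to be arbitrarily singular.

\begin{thm}\label{thm:iitaka}
Let $f:X\to C$ be an algebraic fiber space from a smooth projective variety to a curve of genus at least two, with generic fiber $X_\eta$.
If $K_{X_\eta}$ has growth at most one, then $\kappa(X)=\kappa(X_\eta,K_{X_\eta})+1$.
\end{thm}

A divisor on an $n$-fold that is not big has growth at most $n-1$.
We thus obtain an unconditional statement for threefolds, valid also for $p=2$ and $3$.
For $p>5$, irregular threefolds were studied with the minimal model program in~\cite{Zha20}.

\begin{cor}\label{cor:three}
Let $X$ be a smooth projective threefold.
If $\kappa(X)=0$, then the Albanese morphism of $X$ is surjective.
Furthermore, $\kappa(X)=\kappa(X_\eta,K_{X_\eta})+1$ for every algebraic fiber space from $X$ to a curve of genus at least two.
\end{cor}

The proofs have two parts. The first is numerical and needs no bound on the growth.

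\begin{thm}\label{thm:psef}
Let $f:X\to A$ be a morphism from a smooth projective variety to an abelian variety, and let $\Theta$ be an ample divisor on $A$.
Assume that only finitely many translations of $A$ preserve $f(X)$.
If $K_X$ is pseudo-effective on the generic fiber over $f(X)$, then $cK_X-f^*\Theta$ is pseudo-effective for some $c>0$.
\end{thm}

The closest earlier results are those of Ejiri~\cite[\S6]{Eji22}, where $K_X$ is nef on the generic fiber, and of Ejiri and Patakfalvi~\cite{EP23}.
We need a sharper form (Theorem~\ref{thm:span}), which keeps track of all sections on the generic fiber.

The second part turns pseudo-effectivity into effectivity.
For canonical divisors in characteristic zero, this is the problem of Campana and Peternell, which Schnell approached through singular metrics~\cite{Sch22}.
Our result (Theorem~\ref{thm:main}) concerns arbitrary divisors, and for nef divisors it reads as follows.

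\begin{thm}\label{thm:nef}
Let $f:X\to C$ be an algebraic fiber space from a smooth projective variety to a curve, and let $F$ be a closed fiber.
Let $L$ be a nef divisor on $X$ such that $\kappa(X_\eta,L_\eta)\ge0$ and $L_\eta^2\equiv0$.
Then $\kappa(X,L+\varepsilon F)\ge0$ for every rational number $\varepsilon>0$.
\end{thm}

We do not obtain the whole of Kawamata's theorem: the growth hypothesis remains, and we say nothing about the connectedness of the fibers.
Theorem~\ref{thm:nef} fails when $L_\eta$ has numerical dimension two (Example~\ref{eg:sharp}).
To go further, one must therefore use the canonical divisor in the second part as well.

\section{Notation and conventions}\label{section:notat}
The base field $k$ is algebraically closed of characteristic $p>0$.
The results in Section~\ref{section:intro} can be checked after an extension of $k$, so we assume that $k$ is uncountable.
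The letter $q$ stands for $p^e$.
An \textit{algebraic fiber space} is a morphism $f$ of normal projective varieties with $f_*\O=\O$.
The generic fiber of a morphism from $X$, taken over the image, is denoted by $X_\eta$.

Sections of a divisor $P$ on $X$ are regarded as rational functions, and we write $H^0(P)$ for $H^0(X,\O_X(P))\subseteq k(X)$.
Thus $H^0(P)\subseteq H^0(P')$ if $P\le P'$, and $H^0(P)\subseteq H^0(X_\eta,P)$.
For subsets $V$ and $W$ of a field, $V\cdot W$ is the set of finite sums of products $vw$.
We omit the pullback from the notation when no confusion can arise.

\section{Trace maps of Frobenius morphisms}\label{section:trace}
In this section, $X$ is a smooth projective variety of dimension $n$, and $K=K_X$ is the divisor of a fixed rational $n$-form.
The trace of the $e$-th iterate $F^e$ of Frobenius is then a nonzero additive map $\Tr^e:k(X)\to k(X)$ with $\Tr^e(\psi^q\varphi)=\psi\Tr^e(\varphi)$.
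For every divisor $P$, it induces a surjection $F^e_*\O_X(K+qP)\to\O_X(K+P)$.

\begin{lem}\label{lem:root}
There is an effective ample divisor $H_0$ such that the following hold for every divisor $P$ and every $q$:
\begin{itemize}
\item[$(1)$] Let $U$ be an open subset of $X$, or the generic fiber of a morphism from $X$.
If $H^0(U,qP)\ne0$, then $H^0(U,P+H_0)\ne0$.
\item[$(2)$] For a morphism from $X$ onto a curve, $h^0(X_\eta,qP)\le q^{n-1}h^0(X_\eta,P+H_0)$.
\end{itemize}
\end{lem}
\begin{proof}
Take a very ample divisor $H$ with $H^i(X,K+jH)=0$ for all $i,j>0$, and choose $H_0\ge K+(n+1)H$.
The bundle $F^e_*\O_X(K+q(n+1)H)$ is $0$-regular, hence globally generated.
So it has sections $u_1,\dots,u_{q^n}$ forming a basis of $k(X)$ over $k(X)^q$.
The map $\varphi\mapsto(\Tr^e(u_i\varphi))_i$ embeds $H^0(U,qP)$ into $H^0(U,P+H_0)^{\oplus q^n}$, which proves (1).
If $\K$ is the function field of the curve in (2), this map is linear with respect to the isomorphism $\K^q\cong\K$.
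Since $[\K:\K^q]=q$, we get (2).
\end{proof}

\begin{lem}\label{lem:ample}
Let $f:X\to Y$ be a morphism onto a projective variety.
There is an effective ample divisor $H_2$ such that the following hold whenever $M-H_2$ and $M'-H_2$ are nef:
\begin{itemize}
\item[$(1)$] $\Tr^eH^0(K+qM)=H^0(K+M)$ for all $e$.
\item[$(2)$] $H^0(M)\cdot H^0(M')=H^0(M+M')$.
\item[$(3)$] $H^0(X_\eta,M)=k(Y)\cdot H^0(M)$.
\item[$(4)$] If $0\ne G\in H^0(sM)$, then $\Tr^e\bigl(G\cdot H^0(K+(q-s)M)\bigr)=H^0(K+M)$ for $e\gg0$.
\end{itemize}
\end{lem}
We call such a divisor $M$ \textit{sufficiently ample}.
\begin{proof}
We use Fujita's vanishing theorem~\cite{Fuj83}.
Applied to the kernel of $F_*\omega_X\to\omega_X$ it gives (1), and applied to the ideal of the diagonal of $X\times X$ it gives (2).
Let $\Theta$ be very ample on $Y$.
We may assume that $H^i(X,M+(j-i)f^*\Theta)=0$ for $i>0$ and $j\ge0$.
The Koszul complex then shows that $H^0(M+(j+1)f^*\Theta)=H^0(Y,\Theta)\cdot H^0(M+jf^*\Theta)$ for $j\ge0$, which implies (3).

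For (4), set $Z:=\mathrm{div}(G)+sM$.
As $X$ is smooth, $F^{e_0}_*\O_X(K-Z)\to\O_X(K)$ is surjective for some $e_0$.
By Serre vanishing, $\Tr^{e_0}$ maps $H^0(K-Z+qM)=G\cdot H^0(K+(q-s)M)$ onto $H^0(K+p^{e-e_0}M)$ for $e\gg0$.
We conclude by (1).
\end{proof}

\section{Varieties over subvarieties of abelian varieties}\label{section:pos}
The aim of this section is the following refinement of Theorem~\ref{thm:psef}.

\begin{thm}\label{thm:span}
Let $f:X\to A$ be a morphism from a smooth projective variety to an abelian variety.
Assume that only finitely many translations preserve $Y:=f(X)$.
Let $\Theta$ be an effective very ample divisor on $A$ whose class is symmetric and whose support does not contain $Y$.
Then there are an integer $c>0$ and a divisor $H_1$ on $X$ such that
$$
H^0(X_\eta,mcK_X+H)\subseteq k(Y)\cdot H^0\bigl(X,m(cK_X-f^*\Theta)+H+H_1\bigr)
$$
for every $m\ge0$ and every nef divisor $H$.
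\end{thm}

The idea of gaining a small fixed amount of positivity from each use of the trace map comes from~\cite{EP23}.
We iterate it as in the proof of the invariance of plurigenera by Siu and P\u aun~\cite{Pau07}.
The gain is produced by a Frobenius version of the Gauss map (cf.~\cite{Abr94}), to which we turn first.

For $r>0$, let $\mathcal B_r$ be the image of $f^*F^r_*\O_A\to F^r_*\O_X$, and let $\rho$ be its rank.
Choose $t_1,\dots,t_\rho\in k(Y)$ forming a basis of $\mathcal B_r$ at the generic point.
Let $B_r$ be the divisor of the rational section $t_1\wedge\dots\wedge t_\rho$ of $\det\mathcal B_r$.

\begin{lem}\label{lem:gauss}
There are $r,l>0$ such that $H^0(lB_r-f^*\Theta)\ne0$.
\end{lem}
\begin{proof}
For a closed point $x\in X$, let $\mathfrak a_r(x)\subseteq\O_{A,0}$ be the inverse image of $\mathfrak m_x^{[p^r]}$ under the morphism $f-f(x):X\to A$.
The difference map $A\times A\to A$ identifies $F^{r*}F^r_*\O_A$ with the trivial bundle with fiber $\O_{A,0}/\mathfrak m_0^{[p^r]}$.
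Hence $F^{r*}\mathcal B_r$ is a quotient of a trivial bundle, and its fiber at a general point $x$ is $\O_{A,0}/\mathfrak a_r(x)$.
It follows that $x\mapsto\mathfrak a_r(x)$ is a rational map to a Grassmannian, defined by a subsystem of $|p^rB_r|$.
Let $\mathbb L_r$ be the algebraic closure in $k(X)$ of the function field of its image.

Since Frobenius is flat on $X$, we have $\lambda\in\mathfrak a_r(x)$ if and only if $\lambda^p\in\mathfrak a_{r+1}(x)$.
Therefore $\mathbb L_r\subseteq\mathbb L_{r+1}$, and these fields are equal to one field $\mathbb L$ for $r\gg0$.
We show that $k(Y)\subseteq\mathbb L$.
Let $Z$ be a very general fiber of the rational map defined by $\mathbb L$, and let $x,x'$ be very general points of $Z$.
Then $\mathfrak a_r(x)=\mathfrak a_r(x')$ for all $r$.
By Krull's intersection theorem, $\bigcap_r\mathfrak a_r(x)$ is the ideal of $Y-f(x)$ at the origin, so $Y-f(x)=Y-f(x')$.
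The assumption on $Y$ now forces $f$ to contract $Z$, as required.

Fix $r$ with $\mathbb L_r=\mathbb L$.
The ratios of sections of multiples of $B_r$ form a subfield that is algebraically closed in $k(X)$~\cite[\S1]{Mor87}, so it contains $k(Y)$.
Taking a common denominator, we find $l>0$ and $0\ne u\in H^0(lB_r)$ with $u\cdot f^*H^0(A,\Theta)\subseteq H^0(lB_r)$.
As $|\Theta|$ is free, $u\in H^0(lB_r-f^*\Theta)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:span}]
We first fix the data.
Take $r$, $l$ and $0\ne u\in H^0(lB_r-f^*\Theta)$ as in Lemma~\ref{lem:gauss}, and set $q_0:=p^r$, $s:=l\rho$ and $b:=\dim A+1$.
Define
$$
\Delta(\sigma_1,\dots,\sigma_\rho):=\det\bigl(\Tr^r(t_i\sigma_j)\bigr)_{i,j}.
$$
A section $\sigma$ of $K+q_0P$ gives the homomorphism $\Tr^r(\sigma\,\cdot\,):\mathcal B_r\to\O_X(K+P)$.
Taking determinants, we see that
\begin{equation}\label{eq:det}
\Delta(\sigma_1,\dots,\sigma_\rho)\in H^0(\rho(K+P)-B_r)\quad\text{for all }\sigma_j\in H^0(K+q_0P).
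\end{equation}
The same holds on every \'etale cover of $X$.

Choose $Q$ so that $Q$, $K+Q$ and $2K+Q$ are sufficiently ample, $K+Q$ is effective, and $F^r_*\O_X(K+q_0Q)$ is globally generated.
Then there are $h_1,\dots,h_\rho\in H^0(K+q_0Q)$ such that
$$
G:=u\,\Delta(h_1,\dots,h_\rho)^l\in H^0(s(K+Q))
$$
is nonzero.
By Lemma~\ref{lem:ample}~(4), there is $q_1=p^{e_1}>s$ with
\begin{equation}\label{eq:G}
\Tr^{e_1}\bigl(G\cdot H^0(K+(q_1-s)(K+Q))\bigr)=H^0(2K+Q).
\end{equation}
Fix an integer $N$ prime to $p$ with $N^2\ge q_1(4b+3)$.
Let $\tilde X$ be a connected component of the base change of $X$ by $[N]:A\to A$, and let $\tilde Y\subseteq A$ be its image.
Let $\tilde\Theta$ be the pullback to $\tilde X$ of a member of $|\Theta|$ not containing $\tilde Y$.
On $\tilde X$, the divisors $f^*\Theta$ and $N^2\tilde\Theta$ differ by the divisor of an element of $k(\tilde Y)$.
For a divisor $P$ on $X$ and $a\in\mathbb Z$, set
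$$
\F^a(P):=k(\tilde Y)\cdot H^0(\tilde X,P-a\tilde\Theta).
$$
These spaces decrease with $a$, and $\F^a(P)\cdot\F^{a'}(P')\subseteq\F^{a+a'}(P+P')$.
Also, $H^0(X_\eta,P)\subseteq\F^a(P)$ for $a\ll0$.

The sheaf $F^e_*\O_A(qb\Theta)$ is $0$-regular, hence globally generated.
Thus $k(\tilde Y)\subseteq k(\tilde Y)^q\cdot H^0(\tilde X,qb\tilde\Theta)$, and so
$\F^{qa}(P)\subseteq k(\tilde Y)^q\cdot H^0(\tilde X,P-q(a-b)\tilde\Theta)$.
Together with~\eqref{eq:det}, this gives
\begin{align}
\Tr^e\F^{qa}(K+qP)&\subseteq\F^{a-b}(K+P),\label{eq:loss}\\
u\,\Delta(\sigma_1,\dots,\sigma_\rho)^l&\in\F^{s(a-b)+N^2}(s(K+P))\quad\text{for }\sigma_j\in\F^{q_0a}(K+q_0P).\label{eq:gain}
\end{align}

\begin{cl}\label{cl:step}
Let $\varphi\in H^0(X_\eta,P)$, let $M$ be sufficiently ample, and suppose that $\varphi H^0(M)\subseteq\F^a(P+M)$. Then:
\begin{itemize}
\item[$(1)$] $\varphi^qH^0(K+qM)\subseteq\F^{qa-b-1}(K+q(P+M))$ for every $e\ge0$.
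\item[$(2)$] If $M=Q$, then $\varphi H^0(2K+Q)\subseteq\F^{a+1}(P+2K+Q)$.
\end{itemize}
\end{cl}
We prove (1).
Fix $j$ such that $K+jM$ is sufficiently ample, and let $q'=p^{e'}$ be large.
By Lemma~\ref{lem:ample}~(2),
$$
\varphi^{qq'}H^0(K+qq'M)=(\varphi H^0(M))^{qq'-j}\cdot\varphi^jH^0(K+jM).
$$
The last factor does not depend on $q'$, so this space lies in $\F^{q'(qa-1)}(K+qq'(P+M))$ for $q'\gg0$.
We apply $\Tr^{e'}$, and conclude by~\eqref{eq:loss} and Lemma~\ref{lem:ample}~(1).

We prove (2). Put $Q':=K+Q$.
By (1) with $e=0$, we have $\varphi H^0(Q')\subseteq\F^{a-b-1}(P+Q')$.
By (1) with $e=r$, we have $\varphi^{q_0}h_j\in\F^{q_0(a-b-1)}(K+q_0(P+Q))$.
Hence~\eqref{eq:gain} shows that $\varphi^sG\in\F^{s(a-2b-1)+N^2}(s(P+Q'))$.
Multiplying, we obtain
$$
\varphi^{q_1}G\cdot H^0((q_1-s)Q')\subseteq\F^{q_1(a-2b-1)+N^2}(q_1(P+Q')).
$$
We apply (1) with $e=0$ to the function $\varphi^{q_1}G$ and the divisor $(q_1-s)Q'$.
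By the choice of $N$, this yields
$$
\varphi^{q_1}G\cdot H^0(K+(q_1-s)Q')\subseteq\F^{q_1(a+b+1)}(K+q_1(P+Q')).
$$
Now (2) follows from~\eqref{eq:G} and~\eqref{eq:loss}, and the claim is proved.

Set $c:=2N^2$ and $P_0:=mcK+H+H_2$, and take $\sigma\in H^0(X_\eta,P_0)$.
Choose $M$ so that $M+2iK-Q$ is sufficiently ample for $0\le i\le mN^2$.
We show by induction on $j\ge0$ that
\begin{equation}\label{eq:tower}
\sigma^jH^0(M)\subseteq\F^{jmN^2}(jP_0+M).
\end{equation}
The case $j=0$ is trivial. Assume~\eqref{eq:tower} for $j$.
For $i=0,\dots,mN^2-1$ in turn, we apply Claim~\ref{cl:step}~(2) to the functions $\sigma^jv$ with $v\in H^0(M+2iK-Q)$.
In view of Lemma~\ref{lem:ample}~(2), this gives
$$
\sigma^jH^0(M+2(i+1)K)\subseteq\F^{jmN^2+i+1}(jP_0+M+2(i+1)K).
$$
Multiplying the last of these inclusions by $H^0(H+H_2)$, we find that $\sigma^jH^0(M+P_0)$ lies in $\F^{(j+1)mN^2}((j+1)P_0+M)$.
Since $\sigma H^0(M)\subseteq k(Y)\cdot H^0(M+P_0)$ by Lemma~\ref{lem:ample}~(3), we get~\eqref{eq:tower} for $j+1$.

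For $q\gg0$ we have $H^0(K+qQ)=H^0(M)\cdot H^0(K+qQ-M)$.
So~\eqref{eq:tower} implies that $\sigma^qH^0(K+qQ)\subseteq\F^{qmN^2}(K+q(P_0+Q))$.
Applying $\Tr^e$ and recalling that $1\in H^0(K+Q)$, we obtain
$$
\sigma\in\F^{a}(P_0+K+Q),\qquad\text{where } a:=mN^2-b.
$$

It remains to descend to $X$. Put $a':=m-b-1$.
Since $a\ge N^2(a'+b)$, the sheaf $[N]_*\O_A(a\Theta)\otimes\O_A(-a'\Theta)$ is $0$-regular.
Hence $k(\tilde Y)\subseteq k(Y)\cdot H^0(\tilde X,a\tilde\Theta-a'f^*\Theta)$, and so $\sigma\in k(Y)\cdot H^0(\tilde X,P_0+K+Q-a'f^*\Theta)$.
The degree of $\tilde X\to X$ is prime to $p$, so taking the trace of $k(\tilde X)/k(X)$ allows us to replace $\tilde X$ by $X$.
The theorem follows with $H_1:=H_2+K+Q+(b+1)f^*\Theta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:psef}]
Let $H$ be ample. For each $m$, the divisor $q(mK_X+H)$ has a section on $X_\eta$ for $q\gg0$.
By Lemma~\ref{lem:root}~(1), so does $mK_X+H+H_0$.
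Theorem~\ref{thm:span} then gives the assertion for one ample divisor $\Theta$, and hence for all of them.
\end{proof}

\section{Divisors of linear growth over a curve}\label{section:linear}
In this section, we prove the following theorem, which contains Theorem~\ref{thm:nef}.

\begin{thm}\label{thm:main}
Let $f:X\to C$ be an algebraic fiber space from a smooth projective variety to a curve with function field $\K$, and let $F=f^*c_0$ be a closed fiber.
Let $L$ be a divisor on $X$ such that $\kappa(X_\eta,L_\eta)\ge0$ and $L_\eta$ has growth at most one.
Assume that there is a divisor $H_1$ with
$$
H^0(X_\eta,mL+H)\subseteq\K\cdot H^0(X,mL+H+H_1)
$$
for every $m\ge0$ and every nef divisor $H$.
Then $\kappa(X,L+\varepsilon F)\ge0$ for every rational number $\varepsilon>0$.
\end{thm}

The case $X=C$ is clear, so we assume that $n:=\dim X\ge2$.
Since the base is a curve, $k(X)/\K$ is separable and $X_{\ol\eta}$ is integral~\cite[Corollary~7.3]{Bad01}.

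\subsection{Three lemmas}

\begin{lem}\label{lem:zariski}
Let $D_1,\dots,D_t$ be vertical prime divisors whose union contains no fiber of $f$.
Then there is a curve class $\gamma$ that is nonnegative on effective divisors and satisfies $\gamma\cdot F>0$ and $\gamma\cdot D_i=0$ for all $i$.
\end{lem}
\begin{proof}
Let $H$ be ample.
By Zariski's lemma, the matrix $(D_i\cdot D_j\cdot H^{n-2})$ is negative definite, and its off-diagonal entries are nonnegative.
So there are $a_i\ge0$ such that $\gamma:=(H+\sum a_iD_i)\cdot H^{n-2}$ vanishes on every $D_j$.
This class has the required properties.
\end{proof}

The next lemma is a variant of Nakayama's results on degenerate divisors~\cite[III, \S5]{Nak04}.
Its base $Y$ need not be a curve.

\begin{lem}\label{lem:descent}
Let $f:X\to Y$ be a morphism from a smooth projective variety onto a projective variety.
Let $\mathbb S\supseteq k(Y)$ be a subfield of $k(X)$, algebraically closed in $k(X)$ and of transcendence degree two over $k$.
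Let $D$ and $H$ be effective divisors on $X$, and $T$ an effective Cartier divisor on $Y$. Assume that
\begin{itemize}
\item[$(\rm a)$] $\Sigma:=\mathbb S\cdot\bigcup_mH^0(mD+H)$ has finite dimension over $\mathbb S$, and
\item[$(\rm b)$] $H^0(m(D-f^*T)+H)\ne0$ for every $m\ge0$.
\end{itemize}
Then there are a smooth projective surface $S$ over $Y$ with function field $\mathbb S$, a projective birational morphism $\mu:X'\to X$ that resolves $X\dashrightarrow S$ to a morphism $g:X'\to S$, and an effective $\mathbb Q$-divisor $E$ on $S$, such that $g^*E\le\mu^*D$ and $E-T$ is pseudo-effective.
\end{lem}
\begin{proof}
By flattening~\cite{RG71} and resolution of surfaces, we may take $X'$ normal and $g$ equidimensional.
Note that $g_*\O_{X'}=\O_S$.
For a prime divisor $\Gamma\subset S$, choose a component $\Gamma'$ of $g^*\Gamma$ that minimizes $\ord_{\Gamma'}(\mu^*D)/\ord_{\Gamma'}(g^*\Gamma)$.
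Let this minimum be the coefficient of $\Gamma$ in $E$.
Then $g^*E\le\mu^*D$.

Fix a basis $v_1,\dots,v_t$ of $\Sigma$.
Let $\varphi$ be a nonzero section as in (b), and write $\varphi=\sum\varphi_iv_i$ with $\varphi_i\in\mathbb S$.
It suffices to find a divisor $H_S$, independent of $m$ and $\varphi$, such that
\begin{equation}\label{eq:descent}
\ord_\Gamma\varphi_i\ge-\ord_\Gamma\bigl(m(E-T)+H_S\bigr)\quad\text{for all $i$ and $\Gamma$.}
\end{equation}
Take a divisor $H'\ge\mu^*H$ bounding the poles of the $v_i$.
The coherent sheaf $\Sigma\cap g_*\O_{X'}(H')$ is contained in $\bigoplus\O_S(H_S)v_i$ for some $H_S$.
This gives~\eqref{eq:descent} for every $\Gamma$ that is not the image of a component of $\mu^*D$.

Let $\Gamma$ be one of the finitely many remaining divisors, and let $R$ be the completion of $\O_{S,\Gamma}$.
The scheme $X'_R$ is normal and connected, hence integral.
Therefore $\ord_{\Gamma'}/\ord_{\Gamma'}(g^*\Gamma)$ defines a norm on $\Sigma\otimes_{\mathbb S}\mathrm{Frac}(R)$.
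On a finite-dimensional space over a complete field all norms are equivalent.
So $\min_i\ord_\Gamma\varphi_i$ differs from $\ord_{\Gamma'}\varphi/\ord_{\Gamma'}(g^*\Gamma)$ by a bounded amount, and~\eqref{eq:descent} holds after enlarging $H_S$.
\end{proof}

We return to the situation of Theorem~\ref{thm:main}.
Fix a separating transcendence basis $x_1,\dots,x_{n-1}$ of $k(X)/\K$.
Let $\varphi\mapsto\widehat\varphi=\sum_\alpha(\partial_\alpha\varphi)\xi^\alpha$ be the Taylor expansion, that is, the $\K$-algebra homomorphism $k(X)\to k(X)[[\xi_1,\dots,\xi_{n-1}]]$ with $\partial_0=\mathrm{id}$ and $\widehat{x_i}=x_i+\xi_i$.

\begin{lem}\label{lem:taylor}
Given divisors $D$ and $H$ on $X$, there is an effective divisor $B$ such that $\partial_\alpha\O_X(mD+jH)\subseteq\O_X(mD+jH+|\alpha|B)$ for all $m$, $j$ and $\alpha$.
\end{lem}
\begin{proof}
This is Eisenstein's argument.
Let $y\in k(X)$ and $z:=\widehat y-y$.
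Expanding a separable equation for $y$ over $\K(x_1,\dots,x_{n-1})$, we get a finite sum $z=\sum c_{\beta,i}\,\xi^\beta z^i$ with $c_{\beta,i}\in k(X)$, taken over pairs with $2|\beta|+i\ge2$.
If $B_y\ge0$ bounds the poles of the $c_{\beta,i}$, then induction on $|\alpha|$ gives $\partial_\alpha y\in H^0((2|\alpha|-1)B_y)$ for $\alpha\ne0$.

Cover $X$ by finitely many affine open sets $U$ on which $D$ and $H$ are principal.
The series $\sum a_\alpha\xi^\alpha$ with $a_\alpha\in\O_U(|\alpha|B)$ form a sheaf of rings, in which a series is invertible if $a_0$ is.
By the first paragraph, for large $B$ this ring contains $\widehat y$ for generators $y$ of $\O_X(U)$, and $\widehat y/y$ for local equations $y$ of $D$ and $H$.
The lemma follows.
\end{proof}

\subsection{Reduction to countably many small divisors}
We may replace $L$ by any divisor linearly equivalent to a positive multiple of $L$.
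Thus we may write $L=D-f^*T$, where $D$ is effective and its support contains no fiber of $f$.
If $\deg T\le0$, there is nothing to prove.
Otherwise, after one more such replacement, we may assume that $T\ge c_0$.

\begin{notation}\label{notation}
Fix an effective very ample divisor $H$ with $H\ge H_0$ and $H\ge H_1$.
For $m\ge0$ and $j\ge1$, set $r(m,j):=h^0(X_\eta,mD+jH)$, and set $r(-1,j):=0$.
For fixed $j$ we have $r(m,j)=O(m)$.
The hypothesis of the theorem gives
\begin{equation}\label{eq:P}
H^0(X_\eta,mD+jH)\subseteq\K\cdot H^0\bigl(X,m(D-f^*T)+(j+1)H\bigr).
\end{equation}
Lemma~\ref{lem:root}~(2), applied to $P=mD+H$ and $j\le q<pj$, gives
\begin{equation}\label{eq:poly}
r(m,j)\le(pj)^{n-1}r(m,2).
\end{equation}
We call an effective divisor $Z$ on $X$ \textit{small} if $cD-Z$ is pseudo-effective on $X_\eta$ for some integer $c>0$.
\end{notation}

\begin{prop}\label{prop:many}
If there are uncountably many small horizontal prime divisors, then the conclusion of Theorem~\ref{thm:main} holds.
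\end{prop}
\begin{proof}
Two of these divisors lie on the same irreducible component of the Hilbert scheme.
So there is a nonconstant family $\{Z_t\}$ of effective divisors over a smooth projective curve, one of whose members $Z_{t_0}$ is a small horizontal prime divisor.
All members are numerically equivalent, hence small.
Take a nonconstant function on the parameter curve that vanishes at $t_0$ and has no pole at the finitely many $t$ with $Z_t=Z_{t_0}$.
The sums of the $Z_t$ over its zeros and over its poles are linearly equivalent.
We thus get $y\in k(X)\setminus\K$ whose polar divisor $Z$ is small.

Let $cD-Z$ be pseudo-effective on $X_\eta$.
By Lemma~\ref{lem:root}~(1), for every $m$ there is a nonzero $\psi\in H^0(X_\eta,m(cD-Z)+2H)$.
Suppose that $\varphi_1,\dots,\varphi_t\in H^0(X_\eta,mD+2H)$ are linearly independent over $\K(y)$.
Then the functions $\psi y^i\varphi_l$ with $0\le i\le m$ are linearly independent over $\K$, so $t(m+1)\le r((c+1)m,4)$.
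Hence $t$ is bounded independently of $m$.

Let $\mathbb S$ be the algebraic closure of $\K(y)$ in $k(X)$.
We have checked condition (a) of Lemma~\ref{lem:descent} for the divisor $2H$, and (b) follows from~\eqref{eq:P}.
Let $S\to C$ and $E$ be given by that lemma, and let $F_S$ be the fiber over $c_0$.
The support of $E$ contains no fiber, because that of $D$ does not.
As $E-T$ is pseudo-effective and $\deg T>0$, Lemma~\ref{lem:zariski} shows that $E$ is not vertical.
Hence $E-T+aF_S$ is big for $a\gg0$, and by convexity $E-T+\varepsilon F_S$ is big for every $\varepsilon>0$.
Since $g^*E\le\mu^*D$, the assertion follows.
\end{proof}

From now on, we assume that there are only countably many small horizontal prime divisors, and we derive a contradiction.
Take $B$ as in Lemma~\ref{lem:taylor}, and enlarge it so that $B\sim bH$ for an integer $b>0$.
Since $k$ is uncountable, we can fix a smooth closed point $x\in X_{\ol\eta}$ at which the $x_i-x_i(x)$ are local coordinates, and which lies neither on $D+H+B$ nor on any small horizontal prime divisor.

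\begin{lem}\label{lem:order}
Fix $j\ge1$, and let $w(m)$ be the largest order of vanishing at $x$ of a nonzero element of $H^0(X_{\ol\eta},mD+jH)$.
Then $w(m)=o(m)$.
\end{lem}
\begin{proof}
Set $d:=n-1$.
If $d=1$, then $D_\eta=0$, since otherwise every effective divisor would be small. The assertion is clear in this case.
Let $d\ge2$, and suppose that there are $\delta>0$ and nonzero sections $\varphi_m$ of order at least $\delta m$, for $m$ in an infinite set $I$.

Take $m_1\le m$ in $I$.
Choose a normal projective birational model of $X_{\ol\eta}$, isomorphic to it near $x$, on which $\varphi_{m_1}$ and $\varphi_m$ are morphisms to $\mathbb P^1$.
Their divisors of zeros $M_1$ and $M$ are nef.
The divisor $2m_1D+(2j+1)H$ is $\mathbb Q$-linearly equivalent to the sum of the nef divisor $M_1+\frac{m_1}{m}M+H$ and an effective divisor.
Comparing the asymptotic Riemann--Roch formula with Lemma~\ref{lem:root}~(2) as $q\to\infty$, we get
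$$
\frac{m_1}{m}\,M_1\cdot M\cdot H^{d-2}\le\Bigl(M_1+\frac{m_1}{m}M+H\Bigr)^d\le d!\,r(2m_1,2j+2)\le c_1m_1,
$$
where $c_1$ depends on neither $m_1$ nor $m$.

Write $M=M'+M''$, where $M'$ is the part supported on the components of $M_1$ through $x$.
Since $M_1$ is nef and $H$ is very ample on $X_{\ol\eta}$,
$$
c_1m\ge M_1\cdot M''\cdot H^{d-2}\ge\mult_xM_1\cdot\mult_xM''\ge\delta m_1\mult_xM''.
$$
Fix $m_1\ge2c_1/\delta^2$. Then $\mult_xM'\ge\delta m/2$.
Hence there are a prime divisor $Z\subset X_{\ol\eta}$ through $x$ and $\delta'>0$ such that $\ord_Z\varphi_m\ge\delta'm$ for infinitely many $m$.

Let $\K'/\K$ be a finite extension over which $Z$ is defined.
Vanishing to a given order along $Z$ is a $\K'$-linear condition, so we can find such sections over $\K'$.
Their norms are nonzero sections of $[\K':\K](mD+jH)$ on $X_\eta$, vanishing to order at least $\delta''m$ along the image of $Z$, for a fixed $\delta''>0$.
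Letting $m\to\infty$, we see that the closure of this image is small.
This contradicts the choice of $x$.
\end{proof}

\subsection{Slopes of direct images}
Let $X^\circ$ be the complement of the vertical components of $D$. It maps onto $C$. Define
\begin{align*}
\mathcal V(m,j)&:=(f|_{X^\circ})_*\O_{X^\circ}(mD+jH),\\
\lambda(m,j)&:=\max\{a\in\mathbb Z\mid H^0(X^\circ,mD+jH-aF)\ne0\}.
\end{align*}
By Lemma~\ref{lem:zariski}, we have $0\le\lambda(m,j)\le c_2(m+j)$ for a constant $c_2$.
By the Riemann--Roch theorem,
\begin{equation}\label{eq:RR}
\deg\mathcal G\le\bigl(\lambda(m,j)+g(C)\bigr)\rank\mathcal G
\end{equation}
for every coherent subsheaf $\mathcal G$ of a direct sum of copies of $\mathcal V(m,j)$.
In particular, $\mathcal V(m,j)$ is a vector bundle, of rank $r(m,j)$.
Since $D|_{X^\circ}$ is horizontal, it is a subbundle of $\mathcal V(m+1,j)$. Set
$$
\tau:=\lim_{\delta\to0}\ \sup\{\lambda(m,j)/m\mid1\le j\le\delta m\}.
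$$
This number is finite, and $\tau\ge1$ by~\eqref{eq:P}. We have
\begin{equation}\label{eq:top}
\lambda(i,2)\ge\tau i-1\quad\text{for every }i\ge0.
\end{equation}
Indeed, let $a$ be an integer with $0\le a<\tau i$.
Choose $(m,j)$ with $ij\le m$ and $\lambda(m,j)/m>a/i$.
For $q\gg0$, the $\lfloor qi/m\rfloor$-th power of a section of $mD+jH-\lambda(m,j)F$ on $X^\circ$ is a section of $q(iD+H-aF)$.
So $\lambda(i,2)\ge a$ by Lemma~\ref{lem:root}~(1).

Fix $j\ge1$.
Let $\mathcal U_m\subseteq\mathcal V(m,j+3)$ be the saturation of the subsheaf generated by the global sections, and put $\mathcal U_{-1}:=0$.
Then $\mathcal Q_m:=\mathcal U_m/\mathcal U_{m-1}$ is a vector bundle.
For $0<z<1$, we consider the convergent series
$$
R_j(z):=(1-z)\sum_{m\ge0}r(m,j)z^m,\quad U(z):=\sum_{m\ge0}(\rank\mathcal Q_m)z^m,\quad\Phi(z):=\sum_{m\ge0}(\deg\mathcal Q_m)z^m.
$$
We estimate $\Phi$ from both sides.
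The lower bound is a form of Zhang's inequality of successive minima~\cite{Zha95}.

\begin{lem}\label{lem:lower}
We have $R_j\le U\le R_{j+3}$ and
$$
\Phi\ge zR_j'+\Bigl(\frac{\tau z}{1-z}-1\Bigr)R_j.
$$
\end{lem}
\begin{proof}
Let $0\le i\le m$ and $a_i:=i+\lambda(m-i,2)$.
Take~\eqref{eq:P} with $i$ in place of $m$, and multiply it by a nonzero section of $(m-i)D+2H-\lambda(m-i,2)F$ on $X^\circ$.
We see that the global sections of $\mathcal U_m$ vanishing to order $a_i$ at $c_0$ span a $\K$-space of dimension at least $r(i,j)$.
In particular, $r(m,j)\le\rank\mathcal U_m\le r(m,j+3)$, which gives the first assertion.

For $i=0,\dots,m$ in turn, choose $r(i,j)-r(i-1,j)$ such sections, keeping all the chosen sections independent over $\K$.
Complete them to a generic basis of $\mathcal U_m$ by global sections.
Using~\eqref{eq:top}, we obtain
$$
\deg\mathcal U_m\ge\sum_{i=0}^m\bigl(r(i,j)-r(i-1,j)\bigr)\bigl(i+\tau(m-i)-1\bigr).
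$$
It remains to multiply by $(1-z)z^m$ and sum over $m$.
\end{proof}

The upper bound is the heart of the proof.
It applies the slope method of Bost~\cite{Bos01} to a tensor power with many factors, a device suggested by the work of Calegari, Dimitrov and Tang~\cite{CDT24}.

\begin{prop}\label{prop:upper}
For every integer $t\ge1$ and every $\delta>0$, there is a constant $c_3$ such that
$$
\Phi\le(\tau+\delta)\Bigl(zU'+\frac{zU}{t(1-z)}\Bigr)+c_3U.
$$
\end{prop}
\begin{proof}
For $m\ge0$, consider the subbundle
$$
\mathcal W_m:=\sum_{m_1+\dots+m_t\le m}\mathcal U_{m_1}\otimes\dots\otimes\mathcal U_{m_t}\ \subseteq\ \mathcal U_m^{\otimes t}.
$$
It has a filtration whose graded pieces are the $\mathcal Q_{m_1}\otimes\dots\otimes\mathcal Q_{m_t}$ with $\sum m_i\le m$. Hence
\begin{equation}\label{eq:series}
\sum_m(\rank\mathcal W_m)z^m=\frac{U^t}{1-z},\qquad\sum_m(\deg\mathcal W_m)z^m=\frac{t\,\Phi\,U^{t-1}}{1-z}.
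\end{equation}

Let $w(m)$ be as in Lemma~\ref{lem:order}, for $j+3$ in place of $j$.
For multi-indices $\alpha_1,\dots,\alpha_t$ with $|\alpha_i|\le w(m)$, consider the $\K$-linear map
$$
H^0(X_\eta,mD+(j+3)H)^{\otimes t}\to k(X),\qquad\varphi_1\otimes\dots\otimes\varphi_t\mapsto\prod_{i=1}^t\partial_{\alpha_i}\varphi_i.
$$
These maps have no common kernel.
Indeed, their values at $x$ form the $t$-th tensor power of the $w(m)$-jet map at $x$, which is injective over $\ol\K$.

On $\mathcal W_m$, the orders of the poles of the factors $\varphi_i$ along $D$ add up to at most $m$, rather than $tm$.
By Lemma~\ref{lem:taylor}, each of the maps above therefore sends $\mathcal W_m$ into
$$
(f|_{X^\circ})_*\O_{X^\circ}\bigl(mD+t(j+3)H+tw(m)B\bigr)\cong\mathcal V(m,j_m),
$$
where $j_m:=t(j+3+bw(m))$.
So $\mathcal W_m$ embeds into a direct sum of copies of $\mathcal V(m,j_m)$.
Since $j_m=o(m)$, the definition of $\tau$ and~\eqref{eq:RR} give a constant $c_3\ge0$ with
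$$
\deg\mathcal W_m\le\bigl((\tau+\delta)m+c_3\bigr)\rank\mathcal W_m\quad\text{for all }m\ge0.
$$
We multiply by $z^m$, sum over $m$ using~\eqref{eq:series}, and divide by $tU^{t-1}/(1-z)$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
By Proposition~\ref{prop:many}, it is enough to show that the two estimates above are incompatible.
Fix $0<\delta<1$ with $(\tau+\delta)(1+\delta)+2\delta\le\tau+\frac12$, and fix $t\ge(\tau+1)/\delta$.
Combine Lemma~\ref{lem:lower} with Proposition~\ref{prop:upper}, and multiply by $(1-z)/z$.
As $R_j\le U$, there is $z_j<1$ such that
\begin{equation}\label{eq:ode}
(1-z)R_j'+\tau R_j\le(\tau+\delta)(1-z)U'+2\delta U\quad\text{for }z_j\le z<1.
\end{equation}
Take $z_0\in[z_j,1)$ and put $J(R):=\int_{z_0}^1(1-z)^\delta R(z)\,dz$.
Since $D_\eta$ has growth at most one, $R_j$ and $U$ are $O(1/(1-z))$.
So, for $R=R_j$ or $U$, the integral $J(R)$ is finite and
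$$
\int_{z_0}^1(1-z)^{1+\delta}R'(z)\,dz=(1+\delta)J(R)-(1-z_0)^{1+\delta}R(z_0).
$$
We integrate~\eqref{eq:ode} against $(1-z)^\delta$.
The boundary terms can be dropped, because $R_j(z_0)\le(\tau+\delta)U(z_0)$. We obtain
$$
(\tau+1)J(R_j)\le\bigl(\tau+\tfrac12\bigr)J(U)\le\bigl(\tau+\tfrac12\bigr)J(R_{j+3}).
$$
Given $l>0$, choose $z_0$ so that this holds for $j=2,5,\dots,3l-1$.
Then~\eqref{eq:poly} yields
$$
\Bigl(\frac{\tau+1}{\tau+1/2}\Bigr)^lJ(R_2)\le J(R_{3l+2})\le\bigl(p(3l+2)\bigr)^{n-1}J(R_2).
$$
Since $J(R_2)>0$, this is impossible for large $l$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:nef}]
By Fujita's vanishing theorem, $L_\eta$ has growth at most one.
By Lemma~\ref{lem:ample}~(3), the remaining hypothesis of Theorem~\ref{thm:main} holds with $H_1=H_2$.
\end{proof}

The following example shows that the bound on the growth in Theorems~\ref{thm:nef} and~\ref{thm:main} cannot be raised to two.

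\begin{eg}\label{eg:sharp}
Let $B$ be a curve of genus two, let $W\in\mathrm{Pic}^0(B)$ be very general, and take $0\ne\xi\in H^1(B,W)$.
Then $W$ is not torsion.
By Raynaud's theorem~\cite[Th\'eor\`eme~4.1.1]{Ray82}, no Frobenius pullback of $\xi$ vanishes.
Let $0\to W\to\mathcal E_0\to\O_B\to0$ be the extension defined by $\xi$.

We first check that $H^0(B,S^i\mathcal E_0)=0$ for $i>0$.
A nonzero section would have nonzero image in $\O_B$.
It would thus give an integral curve $\Gamma\subset\mathbb P(\mathcal E_0)$ disjoint from $\mathbb P(\O_B)$.
After a Frobenius base change, we may assume that $\Gamma\to B$ is separable.
Since $(K_{\mathbb P(\mathcal E_0)/B}+\Gamma)\cdot\Gamma=0$, it is then \'etale.
So a Frobenius pullback of $\xi$ vanishes on an \'etale Galois cover $B'$.
This contradicts the Hochschild--Serre sequence, as $H^0(B',W^q)=0$.

Let $u,v$ be a basis of $H^0(\mathbb P^1,\O(1))$. On $B\times\mathbb P^1$, let
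$$
0\to W\boxtimes\O(1)\to\mathcal E\to\O^{\oplus2}\to0
$$
be the extension with class $(\xi\otimes u,\xi\otimes v)$.
Set $X:=\mathbb P(\mathcal E)$ and $L:=\O_X(1)$, and let $f:X\to\mathbb P^1$ be the projection.
Then $L$ is nef.
Over the generic point of $\mathbb P^1$ we have $\mathcal E\cong\O\oplus\mathcal E_0$.
So $L_\eta$ has numerical dimension two, and $h^0(X_\eta,mL)=1$ for all $m\ge0$.
The sheaf $f_*\O_X(L)$ is the kernel $\O(-1)$ of $(u,v):\O^{\oplus2}\to\O(1)$, and the resulting section of $L+F$ vanishes identically on no fiber.
Hence $f_*\O_X(mL)\cong\O(-m)$, and $\kappa(X,L+\varepsilon F)=-\infty$ for every $\varepsilon<1$.
\end{eg}

\section{Varieties of Kodaira dimension zero}\label{section:kappa}
In this section, we deduce Theorems~\ref{thm:iitaka} and~\ref{thm:alb} and Corollary~\ref{cor:three}.

\begin{proof}[Proof of Theorem~\ref{thm:iitaka}]
The inequality $\kappa(X)\le\kappa(X_\eta,K_{X_\eta})+1$ always holds, so we may assume that $\kappa(X_\eta,K_{X_\eta})\ge0$.
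Embed $C$ in its Jacobian. As $g(C)\ge2$, only finitely many translations preserve it.
By Theorem~\ref{thm:span}, the divisor $L:=cK_X-f^*\Theta$ satisfies the hypotheses of Theorem~\ref{thm:main}.
Hence $\kappa(X,K_X-\varepsilon F)\ge0$ for some $\varepsilon>0$.
It follows that $\kappa(X)\ge\kappa(X,K_X+aF)$ for every $a>0$, and the right-hand side equals $\kappa(X_\eta,K_{X_\eta})+1$ for $a\gg0$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:alb}]
Suppose that the Albanese morphism is not surjective.
Its image generates the Albanese variety, so it is not a translate of an abelian subvariety.
Let $A$ be the quotient of the Albanese variety by the largest abelian subvariety preserving this image, and let $f:X\to A$ be the induced morphism.
Then $Y:=f(X)$ has positive dimension, and only finitely many translations preserve it.

Take $\Theta$, $c$ and $H_1$ as in Theorem~\ref{thm:span}.
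That theorem remains true if $c$ is replaced by a multiple, so we may assume that $cK_X\sim D\ge0$.
Let $H$ be ample.
By the theorem, $H^0(m(D-f^*\Theta)+H+H_1)$ contains $h^0(X_\eta,mD+H)$ elements that are linearly independent over $k(Y)$.
Multiplying them by $H^0(Y,m\Theta)$, we get
\begin{equation}\label{eq:add}
h^0(X_\eta,mD+H)\cdot h^0(Y,m\Theta)\le h^0(X,mD+H+H_1).
\end{equation}
The right-hand side is $O(m^2)$.
Therefore $\dim Y\le2$, and $K_{X_\eta}$ has growth at most $2-\dim Y$.

If $\dim Y=1$, then the Stein factorization of $X\to Y$ is a curve of genus at least two.
Theorem~\ref{thm:iitaka} then gives $\kappa(X)\ge1$, a contradiction.
If $\dim Y=2$, then $h^0(X_\eta,mD+H)$ is bounded for every $H$.
So Lemma~\ref{lem:descent} applies, with $T=\Theta|_Y$ and with $\mathbb S$ the algebraic closure of $k(Y)$ in $k(X)$.
As $T$ is big on $S$, so is $E$. Hence $\kappa(X)\ge2$, which is again a contradiction.

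Since $b_1(X)$ is twice the dimension of the Albanese variety, we obtain $b_1(X)\le2\dim X$.
If equality holds, then the Albanese morphism is generically finite.
By~\cite{HPZ19}, a smooth projective variety with Kodaira dimension zero and generically finite Albanese morphism is birational to an abelian variety.
The converse is clear.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:three}]
Let $P$ be a divisor on an $n$-fold that is not big, and let $H$ be a very ample hypersurface.
Then $h^0(mP+H)\le h^0(mP)+h^0(H,(mP+H)|_H)=O(m^{n-1})$, so $P$ has growth at most $n-1$.
Hence the first assertion follows from Theorem~\ref{thm:alb}, and the second follows from Theorem~\ref{thm:iitaka} unless $K_{X_\eta}$ is big.
In that case, Theorem~\ref{thm:span} gives~\eqref{eq:add} with $D=cK_X$ and $Y=C$.
Its left-hand side grows like $m^3$, so $K_X$ is big.
\end{proof}

\end{document}
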